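\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[A short proof of subconvexity]{A short proof of subconvexity for standard $L$-functions in level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

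\begin{abstract}
We give a short proof of the theorem of Hu and Nelson on subconvexity for standard $L$-functions of $\GL_n$ under uniform growth at a varying set of places, the infinite place included. The proof uses classical Rankin--Selberg theory, the $L^2$ theory of Eisenstein series and lattice point counting. It needs no microlocal calculus, no trace formula and no growth bounds for Eisenstein series.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\Q$, with archimedean factor $\prod_{j=1}^n\Gamma_\R(s+\lambda_j)$. Nelson \cite{N21} proved a subconvex bound for $L(\pi,\frac12)$ in the spectral aspect under the uniform growth condition
\begin{equation}\label{eq:growth}
c_0T_\infty\le 1+|\lambda_j|\le T_\infty\qquad(1\le j\le n).
\end{equation}
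Hu and Nelson \cite{HN25} extended it to allow large ramification at a varying set of primes. Their result covers, for instance, twists of a fixed $\pi$ by Dirichlet characters of square conductor prime to its level.

Their proof rests on three earlier papers. A refined microlocal calculus and an archimedean ``volume bound'' come from \cite{N23}. Asymptotics in the Kirillov model and growth bounds for Eisenstein series come from \cite{N21}. A $p$-adic volume bound, uniform in $p$, comes from \cite{HN23}. Closely related are the work of Marshall \cite{Mar} on unitary groups in the depth aspect, and that of Yang \cite{Yang}, who combines a regularized relative trace formula with Nelson's test functions and volume estimates.

We reprove the theorem of Hu and Nelson without using any result from these papers.

\subsection{Uniform growth at finite places}
Let $\q\subseteq p\Z_p$ be a nonzero ideal. Write $K(\q)$ for the principal congruence subgroup of $\GL_n(\Z_p)$, and let $\psi_T$ be a character of $\Q_p$ of conductor $\q^2$. Each $\tau\in M_n(\Z_p/\q)$ gives a character $\chi_\tau(1+x)=\psi_T(\tr x\tau)$ of $K(\q)$. The following notion is that of \cite[\S5.2]{HN25}.

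\begin{definition}
A representation of $\GL_n(\Q_p)$ is \emph{uniform at depth $\q^2$} if $K(\q)$ acts on some nonzero vector by $\chi_\tau$, where $\tau$ has a cyclic vector and $\det\tau$ is a unit.
\end{definition}

\subsection{Main result}
\begin{theorem}[Hu--Nelson]\label{thm:main}
For each $n\ge1$ there is a $\delta>0$ such that the following holds for every $c_0\in(0,1)$, with $C_1$ depending only on $n$ and $c_0$.

Suppose given a finite set $S\ni\infty$ of places of $\Q$, a number $T_\infty\ge1$, and nonzero ideals $\q_p\subseteq p\Z_p$ for the primes $p\in S$. Put $T_p=[\Z_p:\q_p]^2$ and $T=\prod_{v\in S}T_v$. If the unitary cuspidal automorphic representation $\pi$ of $\GL_n$ over $\Q$ satisfies \eqref{eq:growth}, and $\pi_p$ is uniform at depth $\q_p^2$ for every prime $p\in S$, then
\[
|L(\pi,\tfrac12)|\le C_1\,(T^n)^{1/4-\delta}\,C(\pi^S)^{1/2}.
\]
\end{theorem}

Here $C(\pi^S)$ is the product of the local conductors outside $S$. We make no attempt to optimize $\delta$.

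\subsection{Sketch of proof}
As in \cite{N21,HN25}, we integrate a localized cusp form $\varphi\in\pi$ over $H=\GL_{n-1}$ against a wave packet $\Psi$ of Eisenstein series. The integral is roughly $T^{-(n-1)^2/4}L(\pi,\frac12)^{n-1}$. Convexity corresponds to bounding its square by $T^{(n-1)/2}$, and we must save a power of $T$. There are four simplifications.

\emph{The cusp.} In the earlier proofs $\varphi$ is discarded through the pretrace formula, and the cusp must then be controlled by growth bounds for $\Psi$. We keep $\varphi$. By the Rankin--Selberg method, the measure $|\varphi|^2$ integrates the $n$-th power of the height. By a lattice point count, a thin tube around the $H$-orbit covers each point fewer than $(\text{height})^n$ times, by a power. So the cusp is negligible (Theorem \ref{thm:cusp}), and $\Psi$ requires no analysis beyond its $L^2$-norm. In particular we need no invariance under intertwining operators and no estimates for constant terms.

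\emph{The volume bound.} We identify $H\backslash\PGL_n$ with the variety of idempotent matrices of rank one. Along an orbit of the center of $H$, the condition that two tubes meet says that certain explicit quadratic polynomials are small. Their vanishing identically is ruled out by a condition at the real place, which we may impose even when $T_\infty=1$. This treats all places of $S$ at once (Proposition \ref{prop:volume}).

\emph{The real place.} Since we argue by positivity, we need only a Sobolev inequality with finitely many derivatives. It follows from the action of the center of the enveloping algebra. No errors of size $T_\infty^{-\infty}$ occur, so small $T_\infty$ needs no auxiliary parameter.

\emph{Amplification.} The Hecke relations express the period through translates of the $H$-orbit. The tubes around these translates are disjoint outside a small set. Hence they share the total mass of $|\varphi|^2$, and on average each prime of the amplifier receives only a small part of it.

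\subsection{Sources of the ideas}
The period, the wave packet and the shape of the test vectors are from \cite{N21,HN25}, which build on \cite{NV,MV}. Nelson \cite{N21} also introduced the majorization by a mirabolic Eisenstein series together with duality; he applies it to $\Psi$, and we apply it to $\varphi$. The use of a volume bound is due to Marshall \cite{Mar}, and the observation that the center of $H$ suffices for it at a fixed place is due to Nelson \cite{N23}. Lemma \ref{lem:support} is a result of \cite[\S3]{HN25}; we prove it by a lattice duality argument of the kind used in \cite{Howe,Mar}. Lemma \ref{lem:kostant} is a quantitative case of Kostant's description of Whittaker modules \cite{Kos}. Using the center of the enveloping algebra to localize Kirillov vectors is the idea of \cite[Part 3]{N21}. Amplification goes back to \cite{DFI,IS}, and its use through disjoint Hecke translates of tubes to \cite{BL,SV}.

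\subsection{Organization of the paper}
\S\ref{sec:notation} fixes notation and lists standard results. We construct $\varphi$ in \S\ref{sec:whittaker} and the Eisenstein series in \S\ref{sec:eis}. \S\ref{sec:cusp} treats the cusp and \S\ref{sec:amp} the amplification. Theorem \ref{thm:main} is deduced in \S\ref{sec:proof}.

\section{Basic notations}\label{sec:notation}

\subsection{Global}
Put $C=C(\pi^S)$ and $q=\prod_p[\Z_p:\q_p]$, so that $T=T_\infty q^2$. Let $\Sigma$ consist of $S$ and the primes dividing $C$. Until \S\ref{sec:proof} we assume that $n\ge2$.

We fix a small $\eps>0$, to be chosen last. Implied constants may depend on $n,c_0,\eps$, but those in exponents depend only on $n$. We write $X\lessapprox Y$ for $X\ll T^{O(\eps)}Y$. From \S\ref{sec:form} through \S\ref{sec:amp} we assume that $C\le T$ and that $T$ is large. Then $O(1)^{|\Sigma|}\lessapprox1$, so a constant factor may be lost at each place of $\Sigma$.

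Let $G=\GL_n$ and $\bar G=\PGL_n$, and embed $H=\GL_{n-1}$ in both as the upper left block. Let $N\le G$ and $N_H\le H$ be the upper unipotent subgroups. Let $Q\le H$ be the lower triangular subgroup and $Z_H$ the center of $H$. We write $\delta_N,\delta_{N_H},\delta_Q$ for the modular characters, $K$ and $K_H$ for the standard maximal compact subgroups, and $[H]=H(\Q)\backslash H(\A)$, etc. Measures are products of local ones, and integral points have volume one at each prime.

The standard row vectors are $e_1,\dots,e_n$, and the matrix units are $E_{ij}$. Put $e=E_{nn}$. Then $H$ is the centralizer of $e$ in $\bar G$. Norms of vectors and matrices are Euclidean at $\infty$ and maximum norms at primes. The norm of an adelic vector is the product of its local norms.

For $g\in[\bar G]$ define
\[
\hgt^+(g)=\max_{0\ne\xi\in\Q^n}\frac{|\det g|^{1/n}}{\|\xi g\|},\qquad \hgt(g)=\max\bigl(\hgt^+(g),\hgt^+(g^{-t})\bigr).
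\]
We may represent $g$ with $g_p\in K_p$ for all $p$ and $|\det g_\infty|=1$. Let $t_1\le\dots\le t_n$ be the successive minima of $\Z^ng_\infty$. By the geometry of numbers \cite{Cas}, $\prod t_i\asymp1$, the dual lattice has minima $\asymp1/t_i$, and
\[
\hgt(g)\asymp\max(1/t_1,t_n)\gg1.
\]
A lattice with minima $t_i$ has $O(\prod(1+\rho/t_i))$ vectors of length at most $\rho$.

For $h\in[H]$, taking $\xi=e_n$ shows that $|\det h|^{\pm1}\le\hgt(h)^n$. So the lattice of rank $n-1$ attached to $h$ and its dual have no nonzero vector shorter than $\hgt(h)^{-2}$. A reduced basis then gives a representative with
\begin{equation}\label{eq:reduced}
h_p\in K_{H,p}\ \text{ for all }p,\qquad \|h_\infty^{\pm1}\|\ll\hgt(h)^2.
\end{equation}

\subsection{Local}
Let $\psi$ be the standard character of $\A/\Q$, with $\psi_\infty(x)=\exp(2\pi ix)$. Let $\tilde T$ be the idele with components $T_\infty$ at $\infty$, $T_p^{-1}$ at $p\in S$, and $1$ elsewhere. Put $\psi_T(x)=\psi(\tilde Tx)$. We extend $\psi$ and $\psi_T$ to $N$ by summing the superdiagonal entries.

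For $v\in S$, the notation $x\equiv_vy$ means $x\equiv y\bmod\q_p$ if $v=p$, and $x=y+O(T_\infty^{-1/2})$ if $v=\infty$.

We fix $c>0$, small in terms of $n$ and $c_0$. In an expression such as $O(c)$, the implied constant does not depend on $c$. For $p\in S$, let $\beta_p$ be the indicator function of $K(\q_p)$. Put
\[
\beta_\infty(g)=\beta\bigl(T_\infty^{1/2}(g-1)/c\bigr),
\]
where $\beta:M_n(\R)\to[0,1]$ is a fixed smooth function, supported in the unit ball and equal to $1$ on the ball of radius $1/2$.

\subsection{Standard results}\label{sec:standard}
We use the following facts. The Eisenstein series, the Rankin--Selberg unfoldings and the Godement--Jacquet functional equation are recalled where they are needed.

\begin{enumerate}[(A)]
\item \emph{Local parameters.} At every prime, $L(\pi_p,s)=\prod_{j}(1-\alpha_{p,j}p^{-s})^{-1}$ with $|\alpha_{p,j}|\le p^{1/2-1/(n^2+1)}$ \cite{LRS,MS}. The representation $\pi_\infty$ is induced from discrete series of $\GL_1$ and $\GL_2$ twisted by powers $|\det|^\sigma$ with $|\sigma|<1/2$ \cite{JS}. So its infinitesimal character is a multiset $\{\mu_j\}$ with $|\mu_j|=|\lambda_j|+O(1)$. Unitarity gives $\{\mu_j\}=\{-\bar\mu_j\}$.

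\item \emph{Convexity} \cite{Li}. Let $\mathfrak C$ be the analytic conductor of $\pi$. Then $L^\Sigma(\pi\times\tilde\pi,1+\eps)\ll\mathfrak C^\eps$. Also $L(\pi,s)\ll\mathfrak C^{1/4+\eps}$ for $|\Re s-\frac12|\le\eps$ and $|\Im s|\le2$.

\item \emph{The Kirillov model.} A smooth Whittaker function $W$ of $\pi_v$ is determined by $W|_H$, and the norm $\|W\|^2=\int_{N_H\backslash H}|W|^2$ is $G$-invariant \cite{Ber,Bar}. Every smooth function on $H$ that has the correct $N_H$-equivariance and compact support modulo $N_H$ is such a restriction \cite[Proposition 5]{Jac}.

\item \emph{Newvectors} \cite{JPSS,Mat}. Let $C_p$ be the conductor of $\pi_p$. Let $K_0(C_p)\le K_p$ be the subgroup with last row congruent to $(0,\dots,0,*)$ modulo $C_p$. The normalized newvector $W_p$ in the $\psi$-Whittaker model is an eigenvector of $K_0(C_p)$, fixed by the elements with $*\equiv1$. At $t=\diag(p^{m_1},\dots,p^{m_{n-1}},1)$ it equals $\delta_N^{1/2}(t)s_m(\alpha_p)$ if $m$ is a partition, and $0$ otherwise. Here $s_m$ is the Schur polynomial. Cauchy's identity and (A) give $\|W_p\|\ll1$.

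\item \emph{Hecke operators} (Tamagawa's identity; see \cite[\S6]{GJ}). On the spherical vector of a representation of $\GL_r(\Q_\ell)$, the indicator function of the integral matrices with $|\det|=\ell^{-j}$ acts by $\ell^{j(r-1)/2}$ times the $j$-th complete symmetric polynomial in the Satake parameters.
\end{enumerate}

\section{Localized Whittaker functions}\label{sec:whittaker}

\subsection{Main local result}
A \emph{companion matrix} is a matrix $\tau$ with $\tau e_j^t=e_{j+1}^t$ for $j<n$. Given companion matrices $\tau_v$ for $v\in S$, define
\begin{align*}
B_p&=\{b\in K_p: b\tau_pb^{-1}\equiv\tau_p\bmod\q_p\},\\
B_\infty&=\{b\in G(\R):\|b-1\|\le c,\ \|b\tau_\infty b^{-1}-\tau_\infty\|\le T_\infty^{-1/2}\}.
\end{align*}
We integrate over the images of these sets in $\bar G$.

\begin{theorem}\label{thm:local}
Let $v\in S$. There are a companion matrix $\tau_v$ and a vector $W_v$ in the $\psi_T$-Whittaker model of $\pi_v$ with the following properties.
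\begin{enumerate}[(i)]
\item On $H$, the function $W_v$ vanishes outside $N_HQ$, and
\[
W_v(b)=T_v^{\dim Q/4}\beta_v(b)\qquad(b\in Q).
\]
In particular $\|W_v\|\ll1$.
\item If $v=p$, then $\tau_p\in K_p$. The vector $W_p$ is fixed by $K(\q_p^2)$ and is an eigenvector of the group $B_p$, whose index in $K_p$ is $O(T_p^{n(n-1)/2})$. Moreover $L(\pi_p,s)=1$, and $\pi_p$ has conductor $T_p^n$.
\item If $v=\infty$, then $\|\tau_\infty^{\pm1}\|\ll1$. There is a set $\mathcal D$ of $O(1)$ elements of the enveloping algebra such that
\[
|\phi(1)|^2\ll T_\infty^{n(n-1)/2}\sum_{D\in\mathcal D}\int_{B_\infty}|D\phi|^2
\]
for all smooth functions $\phi$ on $G(\R)$ with unitary central character, and
\[
\|E_{i_1j_1}\cdots E_{i_mj_m}DW_\infty\|\ll_mT_\infty^m\qquad(D\in\mathcal D,\ m\ge0).
\]
\end{enumerate}
\end{theorem}

In the proof, which occupies \S\S\ref{sec:linear}--\ref{sec:arch}, we drop the subscript $v$.

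\subsection{Linear-algebraic preliminaries}\label{sec:linear}
For a matrix $\xi$, let $\mathcal R(\xi)$ be the matrix whose $i$-th row is $e_n\xi^{n-i}$. If $\xi$ differs from a companion matrix by an upper triangular matrix, then $\mathcal R(\xi)\in N$. If $\tau$ is a companion matrix, then the columns $\tau^je_n^t$ with $0\le j<n$ form the matrix $\tau^{n-1}$.

Hence, for $\tau$ bounded as in Theorem \ref{thm:local}, every column $y$ and every row $y'$ satisfy
\begin{equation}\label{eq:cyclic}
\max_{0\le j<n}|e_n\tau^jy|\asymp\|y\|,\qquad \max_{0\le j<n}|y'\tau^je_n^t|\asymp\|y'\|,
\end{equation}
with equality at primes.

\subsection{The $p$-adic case}
After conjugating by $K$, we may lift the cyclic matrix in the definition of uniformity to a companion matrix $\tau\in K$.

\begin{lemma}\label{lem:support}
Suppose that a $\psi_T$-Whittaker function $W$ transforms under $K(\q)$ by $\chi_\tau$. If $h\in H$ and $W(h)\ne0$, then $h\in N_HK_H(\q)$.
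\end{lemma}
\begin{proof}
Let $\mathfrak n$ and $\mathfrak b$ be the spaces of strictly upper triangular and upper triangular matrices. Put $\Lambda=hM_n(\q)h^{-1}$. Under the pairing $\psi_T(\tr xy)$, the lattice $\Lambda$ is its own annihilator, and the annihilator of $\mathfrak n$ is $\mathfrak b$.

For $x\in\mathfrak n\cap\Lambda$, compute $W((1+x)h)$ by left and by right equivariance. This gives $\psi_T(\tr x\tau)=\psi_T(\tr xh\tau h^{-1})$. Therefore $h\tau h^{-1}-\tau\in\mathfrak b+\Lambda$. In other words, there is a $\tau'\equiv\tau\bmod\q$ such that $\xi=h\tau'h^{-1}$ lies in $\tau+\mathfrak b$.

Since $e_nh=e_n$, we have $\mathcal R(\xi)=\mathcal R(\tau')h^{-1}$. Thus
\[
h=\mathcal R(\xi)^{-1}\mathcal R(\tau')\in N\,\mathcal R(\tau)K(\q)=NK(\q).
\]
Both factors in such a decomposition of $h$ have last row $e_n$. Taking upper left blocks completes the proof.
\end{proof}

We have $K_H(\q)=(N_H\cap K(\q))(Q\cap K(\q))$, and $\chi_\tau$ is trivial on the second factor. So Lemma \ref{lem:support} and (C) show that the $\chi_\tau$-eigenspace is a line, spanned by a vector $W$ as in (i). The group $B$ normalizes $(K(\q),\chi_\tau)$, so it preserves this line. Modulo $\q$ it contains the unit group of $(\Z_p/\q)[\tau]$, which has at least $2^{-n}T^{n/2}$ elements. This gives the bound for the index.

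For the last assertion of (ii), apply the local functional equation of Godement--Jacquet \cite[Theorem 3.3]{GJ} to the matrix coefficient $\langle gW,W\rangle$ and the Schwartz function $\chi_\tau^{-1}1_{K(\q)}$. The zeta integral is a nonzero constant. The Fourier transform is supported on $\pm\tilde T(\tau+M_n(\q))$, where $|\det|=T^n$. Hence
\[
\gamma(\pi_p,s)=\epsilon(\pi_p,s)\frac{L(\tilde\pi_p,1-s)}{L(\pi_p,s)}
\]
is a constant times $T^{-ns}$. By (A), the two $L$-factors have no common pole. So both equal $1$, and the conductor is $T^n$.

\subsection{The archimedean case}\label{sec:arch}
Put $\hbar=(2\pi iT)^{-1}$. For $Y\in M_n(\R)$, let $X(Y)$ be $\hbar$ times the action of $Y$ on the Whittaker model, and put $X_{ij}=X(E_{ij})$.

Let $P_k$ be the sum of the principal $k\times k$ minors of a matrix, with $P_0=1$. Let $Z_k$ be the operator obtained from $P_k((X_{ij}))$ by averaging each monomial over all orderings of its factors. It comes from the center of the enveloping algebra. By Harish-Chandra's isomorphism it acts by a scalar $z_k=P_k(\diag(\hbar\mu_j))+O(1/T)$.

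If $T$ is large in terms of $c_0$, let $\tau$ be the companion matrix with eigenvalues $\hbar\mu_j$. It is real by (A). If $T$ is bounded, let $\tau$ be the companion matrix with all eigenvalues $1$. In both cases \eqref{eq:growth} and (A) give
\begin{equation}\label{eq:infchar}
\|\tau^{\pm1}\|\ll1,\qquad z_k=P_k(\tau)+O(1/T).
\end{equation}
By (C), there is a smooth vector $W_\infty$ satisfying (i).

Call $X_{ij}$ a \emph{lower letter} if $j\le i<n$. These letters correspond to the Lie algebra of $Q$. Let $\Lambda$ be the functional $W\mapsto W(1)$.

\begin{lemma}\label{lem:kostant}
There are noncommutative polynomials $F_Y$ in the lower letters, linear in $Y$, such that $\Lambda X(Y)=\Lambda F_Y$. They have bounded degree and coefficients $O(\|Y\|)$. The constant term of $F_Y$ is $\tr(Y\tau')$ for a bounded complex companion matrix $\tau'$.
\end{lemma}
\begin{proof}
We have
\[
[X_{ij},X_{kl}]=\hbar(\delta_{jk}X_{il}-\delta_{il}X_{kj}),\qquad \Lambda X_{ij}=\delta_{j,i+1}\Lambda\quad(i<j).
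\]
So for $Y=E_{ij}$ we take $F_Y=\delta_{j,i+1}$ if $i<j$, and $F_Y=X_{ij}$ if $j\le i<n$. These choices make $\tau'$ a companion matrix. It remains to treat the last row.

Regard $\hbar$ as a variable of weight $1$, and give $X_{ij}$ the weight $i-j+1$. The relations above are homogeneous. Each word in $Z_k$ has weight $k$ and contains at most one letter from the last row, and commuting letters preserves both properties. Reorder each word so that the letters with $i<j$ come first and the lower letters come last. Applying $\Lambda$ gives
\[
z_k\Lambda=\Lambda F_k+\sum_{j=1}^n\Lambda X_{nj}F_{kj},
\]
where $F_k$ and $F_{kj}$ are universal polynomials in $\hbar$ and the lower letters, and $F_{kj}$ is homogeneous of weight $j-(n-k+1)$.

All of these variables have positive weight. So $F_{kj}=0$ for $j<n-k+1$, and $F_{k,n-k+1}$ is a constant. Setting $\hbar=0$ shows that this constant is $(-1)^{k-1}$: it comes from the cycle $(n-k+1,\dots,n)$ in the last principal minor. Since $z_k\ll1$, we can solve successively for $\Lambda X_{nn},\Lambda X_{n,n-1},\dots,\Lambda X_{n1}$.
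\end{proof}

Call a smooth vector $W$ \emph{localized} if on $H$ it vanishes outside $N_HQ$, and
\[
W(b)=T^{\dim Q/4}f\bigl(T^{1/2}(b-1)\bigr)\qquad(b\in Q),
\]
where $f$ is supported in the ball of radius $c$ and $\partial^\alpha f\ll_\alpha1$ for all $\alpha$. Thus $W_\infty$ is localized, and localized vectors have norm $O(1)$. Put $\Delta(Y)=X(Y)-\tr(Y\tau)$.

\begin{lemma}\label{lem:localized}
If $W$ is localized, then so are $T^{1/2}\Delta(E_{ij})W$ for all $i,j$, and $T\Delta(\tau^k)W$ for $0\le k<n$.
\end{lemma}
\begin{proof}
Let $Y$ be bounded and $g\in H$. Lemma \ref{lem:kostant} gives
\[
(X(Y)W)(g)=\Lambda\bigl(F_{gYg^{-1}}\,\pi(g)W\bigr).
\]
The right side is a combination of derivatives at $b=1$ of the function $b\mapsto W(bg)$ on $Q$. In particular it vanishes outside the support of $W|_H$.

For $g\in Q$ near $1$, it is $\tr(gYg^{-1}\tau')W(g)$ plus terms $\hbar^ka(g)\partial^\alpha W(g)$. Here $1\le|\alpha|\le k$, and $a$ is smooth with bounded derivatives. Each derivative of $W$ costs $T^{1/2}$, and $g=1+O(T^{-1/2})$ on the support. It follows that $T^{1/2}\Delta'(Y)W$ is localized, where $\Delta'(Y)=X(Y)-\tr(Y\tau')$.

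Substitute $X_{ij}=\tau'_{ji}+\Delta'(E_{ij})$ into $Z_k$, apply the result to $W_\infty$, and evaluate at $1$. This gives $z_k=P_k(\tau')+O(T^{-1/2})$. The last column of a companion matrix consists of the numbers $\pm P_k$. So \eqref{eq:infchar} implies $\tau'=\tau+O(T^{-1/2})$, which proves the first assertion.

Now substitute $X_{ij}=\tau_{ji}+\Delta(E_{ij})$ instead. The gradient of $P_k$ at $\tau$ is $\sum_{i<k}(-1)^iP_{k-1-i}(\tau)\tau^i$. Hence
\[
z_k-P_k(\tau)=\sum_{i=0}^{k-1}(-1)^iP_{k-1-i}(\tau)\,\Delta(\tau^i)+\bigl(\text{words of length}\ge2\text{ in the }\Delta(E_{ij})\bigr),
\]
with bounded coefficients. The left side is $O(1/T)$. By the first assertion, $T$ times each word of length $\ge2$ preserves localized vectors. Induction on $k$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(iii)]
Let $c'>0$ be a constant, small compared with $c$. Let $Y_1,\dots,Y_{n^2-1}$ be the matrices
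\[
c'T^{-1/2}E_{ij}\quad(i<n),\qquad c'\tau^k\quad(1\le k<n).
\]
Put $D_l=Y_l-2\pi iT\tr(Y_l\tau)$, and let $\mathcal D$ consist of the products $D_{l_r}\cdots D_{l_1}$ with $r\ge0$ and $l_1<\dots<l_r$. By Lemma \ref{lem:localized}, the operators $D_l$ and $X_{ij}$ preserve localized vectors. This gives the norm bounds.

Apply the inequality $|F(0)|^2\le2\int_0^1(|F|^2+|F'|^2)$ to the function
\[
F(t)=\exp(-2\pi iTt\tr(Y_l\tau))\,\phi(g\exp tY_l),
\]
for $l=1,2,\dots$ in turn. We obtain
\[
|\phi(1)|^2\ll\sum_{D\in\mathcal D}\int_{[0,1]^{n^2-1}}\Bigl|D\phi\Bigl(\prod_l\exp t_lY_l\Bigr)\Bigr|^2dt.
\]
The product lies in $B_\infty$ if $c'$ is small. Since $\mathcal R(\tau)\in N$, the matrices $E_{ij}$ ($i<n$) and $\tau^k$ ($0\le k<n$) form a bounded basis of $M_n(\R)$ of determinant $\pm1$. So the map $t\mapsto\prod_l\exp t_lY_l$ is an embedding into $\bar G(\R)$ with Jacobian $\asymp T^{-n(n-1)/2}$.
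\end{proof}

\subsection{The cusp form}\label{sec:form}
For $p\notin S$, let $W_p$ be the newvector and put $B_p=K_0(C_p)$, which has index at most $C_p^n$. Let $B$ be the image of $\prod_vB_v$ in $\bar G(\A)$.

The element $a_T=\diag(\tilde T^{n-1},\dots,\tilde T,1)$ conjugates $\psi$ into $\psi_T$. Let $\varphi\in\pi$ be the smooth cusp form whose $\psi$-Whittaker function is
\[
W_\varphi(g)=\delta_{N_H}^{1/2}(a_T)\prod_vW_v\bigl((a_T^{-1}g)_v\bigr).
\]
The scalar factor makes this change of model an isometry for the norms in (C). Put $\Phi=\sum_{D\in\mathcal D}|D\varphi|^2$, a function on $[\bar G]$. It is right invariant under $B_p$ for every prime $p$. Theorem \ref{thm:local} gives
\begin{equation}\label{eq:mean}
|\varphi(g)|^2\lessapprox T^{n(n-1)/2}C^n\int_B\Phi(gb)\,db.
\end{equation}

\section{Eisenstein series}\label{sec:eis}

\subsection{Main statement}
Let $\Omega$ be the set of $s\in(i\R)^{n-1}$ with $\sum s_j=0$ and all $|s_j|\le1$. It carries Lebesgue measure, which is a point mass if $n=2$.

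\begin{theorem}\label{thm:eis}
There are Eisenstein series $E_s$ on $[H]$, for $s\in\Omega$, with the following properties. They are $Z_H(\A)$-invariant, and spherical at $p\notin S$ with Satake parameters $p^{-s_j}$.
\begin{enumerate}[(i)]
\item We have
\[
\prod_j|L(\pi,\tfrac12+s_j)|\prod_{i<j}|s_i-s_j|\lessapprox T^{(n-1)^2/4}\Bigl|\int_{[H]}\varphi E_s\Bigr|.
\]
\item For measurable $\kappa$ with $|\kappa|\le1$, the function $\Psi=\int_\Omega\kappa(s)E_s\,ds$ satisfies
\[
\int_{[H]}|\Psi|^2\hgt^{-\eps}\lessapprox1.
\]
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}
Locally or globally, let $I(s)$ be the space of smooth functions on $H$ with
\[
f(bh)=\delta_Q^{1/2}(b)|b|^sf(h)\quad(b\in Q),\qquad |b|^s=\prod_j|b_{jj}|^{s_j}.
\]
For $f\in I(0)$, let $f_s\in I(s)$ have the same restriction to $K_H$, and let $\|f\|$ be the norm in $L^2(K_H)$. The local Jacquet integral
\[
J(f_s,h)=\int_{N_H}f_s(uh)\psi_T(u)\,du
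\]
extends to an entire function of $s$. It is continuous in $f$, locally uniformly in $s$ and $h$ (see \cite[Theorem 15.4.1]{Wal} and \cite{CS}).

For $K_H$-finite global $f$, let $E_s$ be the continuation of $\sum_{\gamma\in Q(\Q)\backslash H(\Q)}f_s(\gamma h)$. By Langlands' theory (\cite{Lan}; see \cite[Theorem 7.2]{Art}), $E_s$ is regular and uniformly of moderate growth for $s\in\Omega$, and
\begin{equation}\label{eq:planch}
\Bigl\|\int_\Omega\kappa(s)E_s\,ds\Bigr\|^2_{L^2(Z_H(\A)\backslash[H])}\ll\|f\|^2\int_\Omega|\kappa|^2.
\end{equation}

Take $f=\otimes f_v$, with $f_p$ spherical and $f_p(1)=1$ for $p\notin S$. The Rankin--Selberg integral for $\GL_n\times\GL_{n-1}$ (see \cite{Cog}) gives
\begin{equation}\label{eq:RS}
\int_{[H]}\varphi E_s=|a_T|^s\,\frac{\prod_jL(\pi,\frac12+s_j)}{\prod_{i<j}\zeta^S(1+s_j-s_i)}\prod_{v\in S}\mathcal Z_v(s),
\end{equation}
where
\[
\mathcal Z_v(s)=\int_{N_H\backslash H}W_v(h)J(f_{v,s},h)\,dh.
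\]
To see this, insert $|\det h|^w$ with $\Re w$ large, and unfold the Fourier expansion of $\varphi$. At $p\notin S$, use the Casselman--Shalika formula \cite{CS}, (D) and Cauchy's identity. At $v\in S$, substitute $h\mapsto a_Th$; the powers of $\delta_{N_H}(a_T)$ cancel. The integrals at $S$ have compact support modulo $N_H$, so we may continue to $w=0$. No Euler factors of $L(\pi,s)$ are missing, by Theorem \ref{thm:local}(ii).

\subsection{Construction of $f$}
For $v\in S$, let $f_v\in I(0)$ be supported on $QN_H$, with
\[
f_v(u)=T_v^{\dim N_H/4}\beta_v(u)\psi_T(u)^{-1}\qquad(u\in N_H).
\]
Integration in the open cell gives $\|f_v\|\ll1$.

\begin{lemma}\label{lem:zeta}
For $s\in\Omega$ we have $|\mathcal Z_v(s)|\gg T_v^{-(n-1)^2/4}$.
\end{lemma}
\begin{proof}
Up to a positive factor $\asymp1$, the integral $\mathcal Z_v(s)$ equals
\[
\int_Q\int_{N_H}W_v(b)f_{v,s}(ub)\psi_T(u)\,du\,db,
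\]
with $db$ a right Haar measure. Suppose first that $v=\infty$. If the integrand is nonzero, then $ub=b'u'$ with $b'\in Q$ and $u'\in N_H$, where $b$ and $u'$ lie in the support of $\beta_v$.

Since $b'^{-1}u=u'b^{-1}$, both $b'$ and $u$ are $1+O(cT_v^{-1/2})$. In particular the inner integral has compact support, so it does compute $J$. Comparing the strictly upper triangular parts of $ub=b'u'$ gives $u=u'+O(c^2/T_v)$. The integrand is therefore
\[
T_v^{(n-1)^2/4}\beta_v(b)\beta_v(u')(1+O(c)).
\]
Moreover $\beta_v(b)\beta_v(u')=1$ when $b$ and $u$ are within $cT_v^{-1/2}/4$ of $1$. This is a set of measure $\gg T_v^{-(n-1)^2/2}$, and the lemma follows by taking real parts.

If $v=p$, the same argument shows that the integrand is supported on $b,u\in K(\q_p)$. There $u\equiv u'\bmod\q_p^2$, and the integrand equals $T_p^{(n-1)^2/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eis}]
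By the continuity of $J$, we may replace $f_\infty$ by a nearby $K_H$-finite vector, keeping both $\|f_\infty\|\ll1$ and Lemma \ref{lem:zeta}. Part (i) follows from \eqref{eq:RS}, because $\zeta^S(1+it)\lessapprox1/|t|$ for $|t|\le2$. Part (ii) follows from \eqref{eq:planch}, because $\hgt(h)\ge|\det h|^{\pm1/n}$.
\end{proof}

\section{Growth bounds for the cusp form}\label{sec:cusp}

\subsection{Main statement}
Put
\[
V=T^{(n-1)/2}C^n.
\]

\begin{theorem}\label{thm:cusp}
Let $\ell\notin\Sigma$ be a prime and $d$ a power of $\ell$. Let $u\in G(\Q_\ell)$ be such that $u$ and $du^{-1}$ are integral. Then for $0\le R\le T$,
\[
\int_{\substack{h\in[H]\\ \hgt(h)\ge R}}|\varphi(hu)|^2\hgt(h)^\eps\,dh\lessapprox d^{O(1)}\,V\,(1+R)^{-1/2}.
\]
\end{theorem}

The proof is given after three lemmas.

\subsection{A moment of the height}
\begin{lemma}\label{lem:moment}
We have $\int_{[\bar G]}\Phi\,\hgt^{n+2\eps}\lessapprox1$.
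\end{lemma}
\begin{proof}
The mirabolic Eisenstein series
\[
\mathcal E(g,\sigma)=\sum_{\xi\in\mathbb P^{n-1}(\Q)}\bigl(|\det g|/\|\xi g\|^n\bigr)^\sigma\qquad(\sigma>1)
\]
majorizes $\hgt^+(g)^{n\sigma}$. It has a simple pole at $\sigma=1$ with constant residue.

Let $\phi$ be a smooth vector in $\pi$ or $\tilde\pi$, fixed by the principal congruence subgroup of level $M=q^2C\le T^2$. Write $H_\Sigma$, etc., for the products over the places of $\Sigma$. The Rankin--Selberg unfolding \cite{JS,Cog} says that, up to a positive constant depending only on $n$,
\begin{equation}\label{eq:RS2}
\int_{[\bar G]}|\phi|^2\mathcal E(\cdot,\sigma)=\frac{L^\Sigma(\pi\times\tilde\pi,\sigma)}{\zeta^\Sigma(n\sigma)}\int_{K_\Sigma}\int_{N_{H,\Sigma}\backslash H_\Sigma}|W_\phi(hk)|^2|\det h|^{\sigma-1}\,dh\,dk.
\end{equation}
Put $\|\phi\|_*^2=\int_{N_{H,\Sigma}\backslash H_\Sigma}|W_\phi|^2$. By (C), this norm is $K_\Sigma$-invariant.

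We bound $\det h$ in Iwasawa coordinates $hk=utk'$, where $t$ is diagonal and $t_n=1$. Let $m=n(n-1)/2$, and note that $\det t=\prod_i(t_i/t_{i+1})^i$ is a product of $m$ simple roots. At a prime, invariance at level $M$ forces $|t_i/t_{i+1}|_p\le|M|_p^{-1}$ on the support of $W_\phi$. So the finite part of $|\det h|$ is at most $M^m$. At $\infty$, differentiating a Whittaker function along $k'^{-1}E_{i,i+1}k'$ multiplies its value at $utk'$ by $2\pi i\,t_i/t_{i+1}$. Hence
\[
|\det h_\infty|\,|W_\phi(hk)|\ll T_\infty^m\sum_{\phi'}|W_{\phi'}(hk)|,
\]
where $\phi'$ runs over the vectors $T_\infty^{-m}E_{i_1j_1}\cdots E_{i_mj_m}\phi$. On the support we have $|\det h|^\eps\lessapprox1+(|\det h_\infty|/T_\infty^m)^2$. So \eqref{eq:RS2} and (B) give
\begin{equation}\label{eq:RS3}
\int_{[\bar G]}|\phi|^2(\hgt^+)^{n+n\eps}\lessapprox\|\phi\|_*^2+\sum_{\phi'}\|\phi'\|_*^2.
\end{equation}

The same domination lets us take residues at $\sigma=1$ in \eqref{eq:RS2}. It shows that $\|\phi\|_{L^2}/\|\phi\|_*$ is one and the same constant for all $\phi$ in $\pi$ and in $\tilde\pi$. The map $\phi\mapsto[g\mapsto\phi(g^{-t})]$ exchanges $\pi$ and $\tilde\pi$, and preserves the level and the $L^2$-norm. It therefore preserves the right side of \eqref{eq:RS3}. So \eqref{eq:RS3} also holds with $\hgt$ in place of $\hgt^+$.

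Finally take $\phi=D\varphi$ with $D\in\mathcal D$. The right side is then $\lessapprox1$, by Theorem \ref{thm:local} and (D).
\end{proof}

\subsection{Unfolding}
\begin{lemma}\label{lem:unfold}
Let $\U\subseteq\bar G(\A)$ be compact, with $H(\A)\cap\U\U^{-1}\subseteq BB^{-1}$. Let $Y\subseteq H(\A)$ be measurable and left $H(\Q)$-invariant, and put
\[
\nu_{Y,\U}(g)=\#\{\gamma\in H(\Q)\backslash\bar G(\Q):\gamma g\in Y\U\}.
\]
Then for every measurable $F\ge0$ on $[\bar G]$,
\[
\int_{H(\Q)\backslash Y}\int_\U F(hg)\,dg\,dh\lessapprox T^{-(n-1)^2/2}\int_{[\bar G]}F\,\nu_{Y,\U}.
\]
\end{lemma}
\begin{proof}
The left side equals
\[
\int_{H(\Q)\backslash\bar G(\A)}F(g)\vol\{h\in Y:h^{-1}g\in\U\}\,dg.
\]
The volume vanishes unless $g\in Y\U$, and it is always at most $\vol(H(\A)\cap BB^{-1})$. So it suffices to show that the latter is $\lessapprox T^{-(n-1)^2/2}$.

Suppose $h\in H(\Q_v)$ is a scalar multiple of an element of $B_vB_v^{-1}$. Since $e_nh=e_n$, the scalar is a unit at a prime, and has size $\asymp1$ at $\infty$. So $h\in K_{H,p}$ if $v=p$, and $h$ is bounded if $v=\infty$. For $v\in S$ we also have $e_n\tau^jh\equiv_ve_nh\tau^j=e_n\tau^j$ for $0\le j<n$. By \eqref{eq:cyclic}, $h\equiv_v1$. Such $h$ form a set of volume $\ll T_v^{-(n-1)^2/2}$.
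\end{proof}

\subsection{Counting}
\begin{lemma}\label{lem:count}
We have $\nu_{H(\A),B}(g)\ll\hgt(g)^{n+\eps}\bigl(\hgt(g)^{-1/2}+T^{-1/2}\bigr)$.
\end{lemma}
\begin{proof}
Represent $g$ as in \S\ref{sec:notation}, with successive minima $t_i$. The coset $H(\Q)\gamma$ is determined by the idempotent $x=\gamma^{-1}e\gamma$. If $\gamma g\in H(\A)b$ with $b\in B$, then $g^{-1}xg=b^{-1}eb$.

Thus $x$ is integral. Write $x=\eta\xi$, with an integral column $\eta$ and an integral row $\xi$ satisfying $\xi\eta=1$. At each place $v$ there is a scalar $\rho_v$, which is a unit if $v$ is finite, such that
\[
\xi g_v=\rho_v\,e_nb_v,\qquad g_v^{-1}\eta=\rho_v^{-1}\,b_v^{-1}e_n^t.
\]
These vectors are nonzero, so $t_1\ll|\rho_\infty|\ll t_n$. For $v\in S$ we obtain
\begin{equation}\label{eq:bilinear}
(\xi g_v)\,\tau_v^j\,(g_v^{-1}\eta)\equiv_v(\tau_v^j)_{nn}\qquad(0\le j<n).
\end{equation}
Note that \eqref{eq:cyclic} remains valid with $e_nb_v$ and $b_v^{-1}e_n^t$ in place of $e_n$ and $e_n^t$. At $\infty$ this holds because $c$ is small. At a prime it holds because $b_p\in K_p$ commutes with $\tau_p$ modulo $p$.

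We count the pairs $(\xi,\eta)$ with $|\rho_\infty|$ in a dyadic range $[\rho,2\rho]$. There are $O(\prod_i(1+\rho/t_i))$ choices of $\xi$. Given $\xi$, it follows from \eqref{eq:bilinear} that two choices $\eta,\eta'$ satisfy
\[
\eta\equiv\eta'\bmod q,\qquad\|g_\infty^{-1}(\eta-\eta')\|\ll T_\infty^{-1/2}/\rho.
\]
So $g_\infty^{-1}(\eta-\eta')/q$ is a vector of length $O(T^{-1/2}/\rho)$ in the dual lattice. This leaves $O(\prod_i(1+T^{-1/2}t_i/\rho))$ choices of $\eta$.

Put $\Pi(\rho)=\prod_i(1+\rho/t_i)(1+t_i/\rho)$. Keeping the factor $T^{-1/2}$ only for $i=n$, we find that the number of pairs is
\[
\ll\Pi(\rho)\,(T^{-1/2}+\rho/t_n).
\]
Choosing $\eta$ first gives in the same way the bound $\Pi(\rho)(T^{-1/2}+t_1/\rho)$. We have
\[
\min(\rho/t_n,\,t_1/\rho)\le(t_1/t_n)^{1/2}\ll\hgt(g)^{-1/2}.
\]
Since $\log\Pi(\rho)$ is convex in $\log\rho$, we also have
\[
\Pi(\rho)\ll\Pi(t_1)+\Pi(t_n)\asymp t_1^{-n}+t_n^n\asymp\hgt(g)^n.
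\]
There are $O(\hgt(g)^\eps)$ dyadic ranges, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
The function $\Phi$ is right $K_\ell$-invariant. The group $K_\ell\cap uK_\ell u^{-1}$ contains the principal congruence subgroup of level $d$. So \eqref{eq:mean} gives
\[
|\varphi(hu)|^2\lessapprox d^{n^2}T^{n(n-1)/2}C^n\int_B\Phi(hbu)\,db.
\]
Right translation by $B$ changes heights by a factor of at most $2$. Apply Lemma \ref{lem:unfold} with $Y=H(\A)$, $\U=B$ and
\[
F(g)=\Phi(gu)\hgt(g)^\eps\,1_{\hgt(g)\ge R/2}.
\]
By Lemma \ref{lem:count}, the integral in the theorem is
\[
\lessapprox d^{n^2}V(1+R)^{-1/2}\int_{[\bar G]}\Phi(gu)\hgt(g)^{n+2\eps}\,dg.
\]
Translation by $u$ changes heights by a factor of at most $d$. Lemma \ref{lem:moment} completes the proof.
\end{proof}

\section{Amplification}\label{sec:amp}

\subsection{Main statement}
\begin{theorem}\label{thm:period}
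There is a $\theta>0$, depending only on $n$, such that
\[
\mathcal I:=\int_\Omega\Bigl|\int_{[H]}\varphi E_s\Bigr|\,ds\qquad\text{satisfies}\qquad\mathcal I^2\lessapprox VT^{-\theta}.
\]
\end{theorem}

Choose $\kappa$ with $|\kappa|=1$ so that $\kappa(s)\int_{[H]}\varphi E_s\ge0$, and let $\Psi$ be as in Theorem \ref{thm:eis}. Integrals over $[H]$ of a translate of $\varphi$ against $E_s$ or $\Psi$ converge absolutely, by \eqref{eq:reduced} and the rapid decay of cusp forms.

Let $L=T^\theta$, with $\theta$ to be chosen. Let $\mathcal L$ be the set of primes in $[L,2L]$ outside $\Sigma$. Since $qC\le T^2$, we have $|\mathcal L|\gg L/\log L$.

\subsection{The Hecke relation}
For a power $d$ of $\ell\in\mathcal L$, let $x$ run over row vectors representing $(\Z_\ell/d\Z_\ell)^{n-1}$, with the zero class represented by $0$. Put
\[
u_{d,x}=\begin{pmatrix}1_{n-1}&0\\x&d\end{pmatrix}\in G(\Q_\ell).
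\]
Both $u_{d,x}$ and $du_{d,x}^{-1}$ are integral.

\begin{lemma}\label{lem:hecke}
For each $\ell\in\mathcal L$ there is a $d=d_\ell\in\{\ell,\dots,\ell^n\}$ such that
\[
\mathcal I\ll\Bigl|\int_{[H]}F_\ell\Psi\Bigr|,\qquad F_\ell(h):=d^{-(n-1)/2}\sum_{x\ne0}\varphi(hu_{d,x}).
\]
\end{lemma}
\begin{proof}
Let $\lambda(\ell^j)$ be the $j$-th complete symmetric polynomial in the $\alpha_{\ell,i}$. The product of the $\alpha_{\ell,i}$ has modulus $1$. So the recursion between complete and elementary symmetric polynomials shows that $|\lambda(\ell^j)|\ge2^{-n}$ for some $1\le j\le n$. Let $d_\ell=\ell^j$ for the least such $j$.

Fix $s\in\Omega$. For any power $d$ of $\ell$, put
\[
\mathcal P_d=d^{-(n-1)/2}\int_{[H]}\sum_x\varphi(hu_{d,x})\,E_s(h)\,dh.
\]
The sum over $x$ is right $K_{H,\ell}$-invariant as a function of $h$.

The integral matrices with $|\det|=\ell^{-k}$ are represented modulo $K_\ell$ by the products $Au_{d,x}$. Here $d=\ell^i$ with $0\le i\le k$, and $A$ runs modulo $K_{H,\ell}$ over the integral elements of $H(\Q_\ell)$ with $|\det A|=\ell^{i-k}$. Apply (E) to $\varphi$, integrate against $E_s$, and move the sum over $A$ onto $E_s$. By (E) for $H$, it acts there by a scalar $O(\ell^{(k-i)(n-2)/2})$. We obtain
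\[
\lambda(\ell^k)\mathcal P_1=\mathcal P_{\ell^k}+O\Bigl(\ell^{-1/2}\sum_{i<k}|\mathcal P_{\ell^i}|\Bigr)\qquad(k\le n).
\]
By induction and the minimality of $j$, we have $\mathcal P_{\ell^i}\ll|\mathcal P_1|$ for $i<j$. Therefore
\[
\mathcal P_{d_\ell}=\lambda(d_\ell)\mathcal P_1+O(\ell^{-1/2}|\mathcal P_1|).
\]
The matrix $u_{d,0}$ is a scalar times an element of $Z_H$. So the term $x=0$ contributes to $\mathcal P_d$ an amount of modulus $d^{-(n-1)/2}|\mathcal P_1|$. Multiplying by $\kappa(s)$ and integrating over $\Omega$ gives
\[
\int_{[H]}F_\ell\Psi=\bigl(\lambda(d_\ell)+O(\ell^{-1/2})\bigr)\mathcal I.\qedhere
\]
\end{proof}

Let $\U$ be the union of the sets $u_{d_\ell,x}B$ over $\ell\in\mathcal L$ and $x\ne0$.

\begin{lemma}\label{lem:disjoint}
This union is disjoint, and $H(\A)\cap\U\U^{-1}\subseteq BB^{-1}$.
\end{lemma}
\begin{proof}
Suppose that $hu'b'=ub$ in $\bar G(\A)$, where $h\in H(\A)$, $b,b'\in B$, and $u,u'$ are among the $u_{d_\ell,x}$. At places outside $\mathcal L$ we have $h_v=b_vb_v'^{-1}$.

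At $\ell\in\mathcal L$, let $M$ and $M'$ be the lattices spanned by the columns of $u_\ell$ and $u'_\ell$. Then $h_\ell M'=zM$ for a scalar $z$. Each of $M,M'$ is either $\Z_\ell^n$ or of the form
\[
\{(y,t)\in\Z_\ell^{n-1}\times\Z_\ell:t\equiv xy\bmod d_\ell\},\qquad x\ne0.
\]
Only the first kind is stable under $e$, so $M$ and $M'$ are of the same kind. They therefore meet the last coordinate axis in the same lattice, and $z$ is a unit. Both project onto $\Z_\ell^{n-1}$, so $h_\ell\in K_{H,\ell}$. This proves the inclusion. When $h=1$ it gives $M=M'$ for every $\ell$, hence $u=u'$.
\end{proof}

\subsection{The volume bound}
Call $h\in[H]$ \emph{bad} if $\gamma h\in H(\A)\U\U^{-1}$ for some $\gamma\in\bar G(\Q)-H(\Q)$. Otherwise call it \emph{good}.

\begin{proposition}\label{prop:volume}
For $R\ge1$ we have
\[
\int_{\substack{h\in[H]\text{ bad}\\ \hgt(h)\le R}}|\Psi(h)|^2\,dh\lessapprox(LR)^{O(1)}T^{-1/4}.
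\]
\end{proposition}
\begin{proof}
Regard $\mathcal Z=[1,2]\times\prod_{p\in S}\Z_p^\times$ as a subset of $Z_H(\A)$, and give it the normalized additive measure. Translation by $\mathcal Z$ preserves $\Psi$ and changes heights by a bounded factor. By Theorem \ref{thm:eis}(ii), it suffices to prove that
\begin{equation}\label{eq:density}
\vol\{z\in\mathcal Z:hz\text{ is bad}\}\lessapprox(LR)^{O(1)}T^{-1/4}
\end{equation}
whenever $\hgt(h)\ll R$. We represent $h$ as in \eqref{eq:reduced}.

Suppose that $\gamma hz\in H(\A)a$ with $a\in\U\U^{-1}$ and $\gamma\notin H(\Q)$. Then $x=\gamma^{-1}e\gamma$ is a rational idempotent of rank one, different from $e$, and
\begin{equation}\label{eq:conj}
z^{-1}h^{-1}xhz=a^{-1}ea.
\end{equation}
The entries of $x$ are thus $O(R^4)$, with a common denominator $d_\ell d_{\ell'}\le(2L)^{2n}$. So there are $(LR)^{O(1)}$ possible $x$. We fix one and bound the measure of the corresponding set of $z$.

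Put $x_+=(1-e)xe$ and $x_-=ex(1-e)$. These are the last column and the last row of $x$, without the corner entry. Conjugation by $H$ preserves the corner entry, so \eqref{eq:conj} at the real place gives $x_{nn}=1+O(c)\ne0$. If $x_+$ and $x_-$ both vanished, this would force $x=e$. Choose a sign with $x_\pm\ne0$, and put $y=h^{-1}xh$. By \eqref{eq:reduced} and the product formula for a nonzero entry of $x_\pm$,
\begin{equation}\label{eq:product}
\prod_{v\in S}\|y_\pm\|_v\gg R^{-2}\prod_{v\in S}\|x_\pm\|_v\ge R^{-2}(2L)^{-2n}.
\end{equation}

Let $v\in S$. Since $a_v\in B_vB_v^{-1}$, equation \eqref{eq:conj} gives $\tr(z^{-1}yz\,\tau_v^j)\equiv_v(\tau_v^j)_{nn}$ for $0\le j<n$. Conjugation by $z$ multiplies $y_\pm$ by $z_v^{\mp1}$ and fixes the rest of $y$. After multiplication by $z_v$, the condition reads
\begin{equation}\label{eq:quadratic}
\tr(y_-\tau_v^j)\,z_v^2+m_j\,z_v+\tr(y_+\tau_v^j)\equiv_v0,
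\end{equation}
where $m_j$ does not depend on $z$. By \eqref{eq:cyclic}, for some $j$ this polynomial has a coefficient of size $\gg\|y_\pm\|_v$.

Suppose that the solutions $z_v$ of \eqref{eq:quadratic} have measure $\omega_v>0$. Then three of them lie at mutual distance $\gg\omega_v$. Lagrange interpolation bounds every coefficient by $O(T_v^{-1/2}\omega_v^{-2})$, uniformly in $v$. Hence
\[
\omega_v\ll T_v^{-1/4}\|y_\pm\|_v^{-1/2}.
\]
Multiplying over $v\in S$ and using \eqref{eq:product} gives \eqref{eq:density}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:period}}
By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
|F_\ell(h)|^2\le\sum_{x\ne0}|\varphi(hu_{d_\ell,x})|^2,
\end{equation}
and the sum has $L^{O(1)}$ terms. Let $1\le R\le T$. We split the integral in Lemma \ref{lem:hecke} into three parts, and apply Cauchy--Schwarz to each.

For $\hgt(h)>R$, we use Theorems \ref{thm:cusp} and \ref{thm:eis}(ii). For bad $h$ with $\hgt(h)\le R$, we use Theorem \ref{thm:cusp} over all of $[H]$, together with Proposition \ref{prop:volume}. For good $h$ with $\hgt(h)\le R$, we use Theorem \ref{thm:eis}(ii). For some $A\ge1$ depending only on $n$, this gives
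\begin{equation}\label{eq:three}
\mathcal I^2\lessapprox L^AR^{-1/2}V+(LR)^AT^{-1/4}V+\int_{h\text{ good}}|F_\ell(h)|^2\,dh.
\end{equation}

Let $Y\subseteq H(\A)$ be the set of good elements. We claim that $\nu_{Y,\U}\le1$. Indeed, if $\gamma_1g\in h_1\U$ and $\gamma_2g\in h_2\U$ with $h_1,h_2\in Y$, then $\gamma_2\gamma_1^{-1}h_1\in H(\A)\U\U^{-1}$. Since $h_1$ is good, $\gamma_2\gamma_1^{-1}\in H(\Q)$.

Now \eqref{eq:CS}, \eqref{eq:mean} and Lemmas \ref{lem:disjoint}, \ref{lem:unfold} and \ref{lem:moment} give
\[
\sum_{\ell\in\mathcal L}\int_{h\text{ good}}|F_\ell|^2\lessapprox T^{n(n-1)/2}C^n\int_{H(\Q)\backslash Y}\int_\U\Phi(hg)\,dg\,dh\lessapprox V\int_{[\bar G]}\Phi\lessapprox V.
\]
So for some $\ell\in\mathcal L$, the last term of \eqref{eq:three} is $\lessapprox V/L$. Take
\[
R=L^{2A+2},\qquad\theta=\frac1{4(2A^2+3A+1)}.
\]
Then $R\le T$, and the first two terms of \eqref{eq:three} both equal $V/L$. \qed

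\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Reductions}
If $n=1$, then $L(\pi,\frac12)=L(\frac12+it,\chi)$, where $\chi$ has conductor $q^2C$ and $1+|t|\le T_\infty$. Heath-Brown's classical bound \cite{HB} gives $L(\pi,\frac12)\ll(TC)^{3/16+\eps}$, which suffices.

Let $n\ge2$. By Theorem \ref{thm:local}(ii), the analytic conductor of $\pi$ is $O(T^nC)$. If $C>T$, then (B) gives
\[
L(\pi,\tfrac12)\ll(T^nC)^{1/4+\eps}\le T^{n/4-1/8}C^{1/2}
\]
for small $\eps$. If $T$ is bounded, (B) again suffices. We may thus assume that $C\le T$ and that $T$ is large, as we did above.

\subsection{Finishing the proof}
Theorems \ref{thm:eis}(i) and \ref{thm:period} combine to give
\begin{equation}\label{eq:average}
\int_\Omega\prod_j|L(\pi,\tfrac12+s_j)|\prod_{i<j}|s_i-s_j|\,ds\lessapprox T^{n(n-1)/4-\theta/2}C^{n/2}.
\end{equation}
By (B) and Cauchy's integral formula, there is an $M$ with
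\[
T^{n/4}\le M\lessapprox T^{n/4}C^{1/4}
\]
that bounds both $|L(\pi,s)|$ and $|L'(\pi,s)|$ on the segment $\frac12+i[-1,1]$. Write $|L(\pi,\frac12)|=\rho M$, so that $0\le\rho\le1$.

On the part of $\Omega$ where all $|s_j|\le\rho/2$, we have $|L(\pi,\frac12+s_j)|\ge\rho M/2$. By scaling, the left side of \eqref{eq:average} is
\[
\gg(\rho M)^{n-1}\rho^{\,n-2+(n-1)(n-2)/2}\ge\rho^{n^2}T^{n(n-1)/4}.
\]
Hence $\rho\lessapprox T^{-\theta/(2n^2)}C^{1/(2n)}$. Since $n\ge2$, it follows that
\[
|L(\pi,\tfrac12)|\lessapprox T^{n/4-\theta/(2n^2)}C^{1/2}.
\]
Choosing $\eps$ small in terms of $n$ proves the theorem, with $\delta=\theta/(4n^3)$. \qed

\begin{thebibliography}{99}

\bibitem{Art} J. Arthur, \emph{An introduction to the trace formula}, in: Harmonic analysis, the trace formula, and Shimura varieties, Clay Math. Proc. 4, 2005, 1--263.

\bibitem{Bar} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003), 207--252.

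\bibitem{Ber} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. 1041, 1984, 50--102.

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003), 153--171.

\bibitem{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups. II. The Whittaker function}, Compositio Math. 41 (1980), 207--231.

\bibitem{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{Cog} J. W. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, Fields Inst. Monogr. 20, 2004, 1--96.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions. II}, Invent. Math. 115 (1994), 219--239.

\bibitem{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.

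\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions. II}, Quart. J. Math. Oxford 31 (1980), 157--167.

\bibitem{Howe} R. Howe, \emph{Some qualitative results on the representation theory of $\mathrm{Gl}_n$ over a $p$-adic field}, Pacific J. Math. 73 (1977), 479--538.

\bibitem{HN23} Y. Hu and P. D. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, arXiv:2309.06314.

\bibitem{HN25} Y. Hu and P. D. Nelson, \emph{The subconvexity bound for standard $L$-function in level aspect}, arXiv:2503.12310.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995), 301--320.

\bibitem{Jac} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010), 269--324.

\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981), 199--214.

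\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations. I}, Amer. J. Math. 103 (1981), 499--558.

\bibitem{Kos} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978), 101--184.

\bibitem{Lan} R. P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, 1976.

\bibitem{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), 727--755.

\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2, 1999, 301--310.

\bibitem{Mar} S. Marshall, \emph{Subconvexity for $L$-functions on $\mathrm U(n)\times\mathrm U(n+1)$ in the depth aspect}, arXiv:2309.16667.

\bibitem{Mat} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013), 1191--1214.

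\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES 111 (2010), 171--271.

\bibitem{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004), 58--93.

\bibitem{N21} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{N23} P. D. Nelson, \emph{Spectral aspect subconvex bounds for $\mathrm U_{n+1}\times\mathrm U_n$}, Invent. Math. 232 (2023), 1273--1438.

\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021), 1--209.

\bibitem{SV} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.

\bibitem{Wal} N. R. Wallach, \emph{Real reductive groups. II}, Academic Press, 1992.

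\bibitem{Yang} L. Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2309.07534.

\end{thebibliography}
\end{document}
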